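\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Del}[2]{\mathbf{Del}_{#1}(#2)}
\newcommand{\Bin}[2]{\mathbf{Bin}(#1,#2)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\near}{\operatorname{near}}
\newcommand{\far}{\operatorname{far}}

\title{Smoothed Trace Reconstruction\\ at Vanishing Retention and Perturbation Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take an arbitrary $n$-bit string and flip each bit with probability $\sigma$. For constant $\sigma$, which includes uniformly random strings, we prove that the result can be reconstructed exactly from polynomially many traces if and only if the retention probability $p$ is at least $\exp(-O(\sqrt{\log n}))$. Between this threshold and $p=1/n$, the optimal number of traces and the optimal running time are both $\exp(\Theta(\log^2(1/p)))$. For constant $p$, polynomially many traces suffice even when $\sigma$ is as small as $\exp(-(\log n)^{\Omega(1)})$.
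\end{abstract}

\section{Introduction}

A \emph{trace} of a string $x\in\{0,1\}^n$ is the subsequence obtained by keeping each bit independently with probability $p$. In trace reconstruction one must recover $x$ exactly from as few independent traces as possible.

The question that has driven the subject is whether polynomially many traces are enough. For worst-case strings and constant $p<1$ it was recently answered. Burudgunte, Valiant and Wang~\cite{BVW} proved that $\exp(p^{-7/3}\log^{O(1)}n)$ traces suffice, and $n^{\Omega(\log\log n)}$ traces are necessary~\cite{OAIlower}.

Two questions follow. First, the upper bound is exponential in a power of $1/p$, as are its later improvements. Is that the real cost of short traces? Second, the lower bound shows that hard strings exist, but not how rare they are. How much must a string be disturbed before it becomes easy?

We study both questions in the smoothed model of Chen, De, Lee, Servedio and Sinha~\cite{CDLSS}. A random string is \emph{$\sigma$-smoothed} if its bits are independent and each takes either value with probability at least $\sigma$. The individual biases are adversarial and unknown. The case $\sigma=\frac12$ is the average case, and $\sigma\approx1/n$ is essentially the worst case. The bound of~\cite{CDLSS} is $n^{O(\log(2/p)/(\sigma p))}$ traces, which is polynomial only if $\sigma$ and $p$ are both constant. We improve the dependence on each parameter exponentially.

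\begin{theorem*}
There is an absolute constant $c$ with the following property. Let $p,\sigma\ge 1/n$ and $\lambda=\frac{\log n}{\sigma p}$. A $\sigma$-smoothed string can be reconstructed with high probability from
\[
n^{c}\cdot\exp\Big(\min\big\{c\,\sigma^{-1}\log^2\lambda,\ \ p^{-7/3}\log^{c}\lambda\big\}\Big)
\]
traces. Conversely, if $p$ is small and $\sigma\ge p^{1/5}$, then $\exp(\Omega(\log^2(1/p)))$ traces are necessary.
\end{theorem*}

For constant $\sigma$ this locates the boundary of the polynomial regime: polynomially many traces suffice exactly when $p\ge\exp(-O(\sqrt{\log n}))$. Beyond that boundary the two bounds agree up to the constant in the exponent. At $p=n^{-0.1}$, for instance, the bounds cited above are $\exp(n^{\Omega(1)})$, while the truth is $n^{\Theta(\log n)}$. For constant $p$, flipping a random $\exp(-(\log n)^{\Omega(1)})$ fraction of the bits of any string makes it reconstructible from polynomially many traces. This answers the question in~\cite{CDLSS} of whether the dependence $n^{1/\sigma}$ can be improved.

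The theorem does not narrow the gap between the known bounds for unperturbed worst-case strings. That problem remains open.

\medskip\noindent{\bf Finding a place in the trace:}

We recover $x$ from left to right. To learn the next bit, we need to know roughly which part of a trace comes from the end of the known prefix. This is difficult when the underlying string is repetitive and the flips are rare, or when few bits survive. We do not align individual traces. Instead we give each position of each trace a signed weight, in such a way that in expectation only a short window of $x$ contributes. The cost is a factor $n^{O(1)}$, with an exponent independent of $p$ and $\sigma$.

\medskip\noindent{\bf Reading the next bit:}

When $p$ is small, a trace almost never shows two nearby bits of $x$ together. What we can measure are counts of short subsequences. We show that a linear combination of subsequence counts of logarithmic length can single out one prefix of a smoothed string from all the others in the window. This yields the first bound. For the second bound we apply the induction of~\cite{BVW} inside the window.

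\medskip\noindent{\bf Traces and running time:}

The first bound comes with an algorithm. Its running time is $n^{O(1/\sigma)}\exp(O(\sigma^{-1}\log^2\lambda))$, counted in arithmetic operations. For constant $\sigma$ the polynomial-time regime therefore coincides with the polynomial-sample regime. The second bound concerns the number of traces only.

\subsection{Outline}
Section~\ref{sec:notation} fixes notation and Section~\ref{sec:strategy} explains the argument informally. Section~\ref{sec:anchors} constructs the weights that select a window. Section~\ref{sec:isolate} isolates a prefix by subsequence counts, and Section~\ref{sec:smallp} uses this to read a bit when $p$ is small. Section~\ref{sec:smallsigma} reads a bit when $\sigma$ is small. Section~\ref{sec:main} proves the lower bound and the main result, Theorem~\ref{thm:main}. Section~\ref{sec:tools} collects standard tools.

\subsection{Related Work}

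The problem was brought to theoretical computer science by Batu, Kannan, Khanna and McGregor~\cite{BKKM}. For constant $p$, the worst-case upper bound went from $\exp(O(n^{1/3}))$~\cite{DOS,NP} to $\exp(\tilde O(n^{1/5}))$~\cite{Chase} before becoming quasipolynomial in~\cite{BVW}. It has since been sharpened to $\exp(O(p^{-1}(\log n)^3(\log\log n)^6))$~\cite{OAIupper}, and a quasipolynomial-time decoder is known~\cite{OAItime}.

For uniformly random strings and constant $p$, subpolynomially many traces suffice~\cite{PZ,HPPZ,Rub}, so our bound is of no interest in that case. From those papers we take the scheme of locating the known prefix in the traces and then solving a randomly shifted local problem. Their alignment tests rely on the string being uniformly random. The closest earlier work is~\cite{CDLSS}, which recovers the multiset of contiguous substrings of length $O(\sigma^{-1}\log n)$ and assembles $x$ from them. Its perturbation rate corresponds to $2\sigma$ in our notation.

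Small retention probabilities are tied to the \emph{$k$-deck problem}, which asks how large $k$ must be for the counts of subsequences of length $k$ to determine a string~\cite{MMSSS}. A length of $O(\sqrt n)$ suffices~\cite{KR}, and $\exp(\Omega(\sqrt{\log n}))$ can be necessary~\cite{DS}. The first result gives a worst-case bound of $\exp(\tilde O(\sqrt n))$ traces for all $p\ge1/n$; see~\cite{MPV} for this connection. We use it on strings of length $O(\sigma^{-1}\log n)$. Our lower bound is the usual count of possible decks, applied to a short prefix.

Several tools come from elsewhere. Splitting one trace into independent traces is an idea of~\cite{BVW}. The algebra of subsequence counts goes back to Magnus and to Chen, Fox and Lyndon~\cite{CFL}. Section~\ref{sec:anchors} is in the spirit of multilinear Littlewood--Offord inequalities~\cite{CTV} and of the smoothed analysis of tensor decomposition~\cite{BCMV}. The estimator in Lemma~\ref{lem:moments} extends the generating function identity of~\cite{DOS,NP}. The test in Lemma~\ref{lem:test} uses a Christoffel function to find the support of a measure from its moments, as in~\cite{LP}.

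\section{Notation and Deletion Channel Basics}\label{sec:notation}

We write $x_{\le t}$, $x_{<t}$, $x_{>t}$ and $x_{(s,t]}$ for the evident substrings, and $\Del{p}{x}$ for the law of a trace. Logarithms are natural and implied constants are absolute.

\begin{definition}
A random string $x\in\{0,1\}^n$ is \emph{$\sigma$-smoothed} if its bits are independent and $\Pr[x_i=1]\in[\sigma,1-\sigma]$ for all $i$. A reconstruction algorithm is given $n,\sigma,p$ and independent traces of a single draw of $x$. Its success probability is taken over $x$, the traces and its own randomness.
\end{definition}

Throughout, $n$ is large, $1/n\le\sigma\le\frac12$ and $p\ge 1/n$. For the upper bounds we assume $p\le\frac12$, since we may delete further bits ourselves. Put
\[
K=\lceil\lambda\rceil=\Big\lceil\frac{\log n}{\sigma p}\Big\rceil,\qquad m=K^{17}.
\]
Thus $\log n$, $1/\sigma$ and $1/p$ are all at most $K$, and $K\le n^3$.

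We pad $x$ on each side with $m^{C_0}$ fair bits of our own, where $C_0\ge3$ is an absolute constant fixed in Section~\ref{sec:smallsigma}. Traces of the padded string can be simulated. From here until Section~\ref{sec:main}, $x$ denotes the padded string. It is $\sigma$-smoothed and has length $N=n^{O(1)}$. By \emph{step $d$} we mean the task of finding $x_{d+1}$ given $x_{\le d}$, where $m^{C_0}\le d<m^{C_0}+n$.

\begin{definition}
For binary strings $g$ and $w$, let $\binom gw$ be the number of occurrences of $w$ as a subsequence of $g$. A \emph{feature of degree at most $k$} is a function on binary strings of the form $f(g)=\sum_{|w|\le k}c_w\binom gw$. We identify $f$ with its coefficient vector and write $\|f\|$ for the Euclidean norm of that vector.
\end{definition}

With noncommuting variables $Z_0,Z_1$ and $Z_w=Z_{w_1}\cdots Z_{w_{|w|}}$, define
\[
S(g)=(1+Z_{g_1})\cdots(1+Z_{g_{|g|}})=\sum_w\binom gw Z_w .
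\]
Then $S(gg')=S(g)S(g')$, and $S(g)$ is invertible as a formal power series. The closure properties of features that we need are in Lemma~\ref{lem:features}.

The next lemma is the two-copy version of~\cite[Lemma 17]{BVW}. Define $p'\in[p/2,p]$ by $(1-p')^2=1-p$.

\begin{lemma}\label{lem:split}
From one sample of $\Del{p}{g}$ one can generate two independent samples of $\Del{p'}{g}$.
\end{lemma}
\begin{proof}
Send each symbol of the trace to the first copy only, the second copy only, or both, with probabilities $p'(1-p')/p$, $p'(1-p')/p$ and $p'^2/p$. Each bit of $g$ then reaches each copy independently with probability $p'$.
\end{proof}

\section{Proof Strategy and Discussion}\label{sec:strategy}

The proof uses one principle twice. A string has only polynomially many positions, while a logarithmic number of observed bits gives rise to a space of statistics of larger polynomial dimension. So some statistic vanishes at every position outside a chosen window. The fresh randomness inside the window makes it unlikely to vanish there too.

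\medskip\noindent{\bf Anchors:}

To each position $t$ of $x$ we attach a vector $v_t$. Its entries are expected products of $j$ trace symbols, read at prescribed offsets before $t$. There are $K$ choices for each offset, and $K^j>N$. Given a window $J$, we can therefore choose $\phi$ orthogonal to every $v_t$ with $t\notin J$. The numbers $\langle\phi,v_t\rangle^2$ are nonnegative weights supported on $J$, and Lemma~\ref{lem:split} lets us estimate averages against them.

The work is to show that these weights are not too small. Each of the $j$ symbols loses a factor $K^{O(1)}$, because its origin in $x$ is uncertain and the flips are sparse. But $j\approx\log N/\log K$, so the total loss is $N^{O(1)}$ whatever $K$ may be. This is why $p$ and $\sigma$ disappear from the exponent of $n$.

\medskip\noindent{\bf Subsequence counts:}

With an anchor we can estimate geometrically weighted sums of any feature of degree $k$ over the prefixes of $y=x_{>d}$, at cost $m^{O(k)}$. Only the first $m^2$ prefixes matter. The $2^h$ strings of length $h$ give $2^h$ orthonormal monomials in degree $h$, and at most $2m^2$ of them can be close to a space of dimension $m^2$. For $h=O(\sigma^{-1}\log m)$ this produces a feature that equals $1$ on one short prefix of $y$ and $0$ on the rest.

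The algorithm never finds this feature. Its existence shows that every string with the wrong first bit violates a quadratic inequality that true prefixes of $y$ satisfy, and the inequality can be checked from the estimated sums.

\medskip\noindent{\bf Why the exponent is $\log^2(1/p)$:}

The upper bound measures statistics of order about $\log(1/p)$, and each order costs a power of $p$. Neither factor can be avoided. A window of length $p^{-1/2}$ has more possible contents than its subsequence counts of much smaller order can describe. A trace retains $k$ bits of that window with probability at most $p^{k/2}$.

\section{Anchors}\label{sec:anchors}

The goal of this section is Proposition~\ref{prop:anchor}. It lets us take averages over traces that begin in a chosen window of the known prefix.

\subsection{Probes}

Let $j$ be the least integer with $K^j>N$. Then $K^j=n^{O(1)}$ and $j\le K$. Put $B=K^{10}$ and $W=K^{14}$. Write $X_i=2x_i-1$, with $X_i=0$ for $i\le0$.

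Fix a position $t$, and retain each integer position before $t$ independently with probability $p'$. For $1\le e\le jK$, \emph{probe $e$} is the $(eB)$-th retained position, counting backward from $t$. Its \emph{cell} is the set of positions whose distance from $t$ lies in
\[
\big((e-\tfrac12)B/p',\ (e+\tfrac12)B/p'\big].
\]
The cells are disjoint and lie in $[t-W,t)$. By a Chernoff bound, probe $e$ misses its cell with probability at most $2\exp(-\Omega(B/e))\le\exp(-K^7)$.

Divide the probes into $j$ consecutive groups of $K$. An index $a\in\{1,\ldots,K\}^j$ selects one probe from each group. If the selected probes fall at positions $i_1,\ldots,i_j$, define
\[
v_t(a)=\E\big[X_{i_1}\cdots X_{i_j}\cdot\mathbf 1[\text{each selected probe is in its cell}]\big].
\]
The expectation is over the retained positions only. The vector $v_t$ depends only on the bits in $[t-W,t)$, and it can be computed from them in time $n^{O(1)}$ by dynamic programming. For a function $\psi$ from strings to $[-1,1]$, put
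\[
\bar\psi(t)=\E_{V\sim\Del{p}{x_{>t}}}[\psi(V)],\qquad G_\psi=\sum_{t=1}^N\bar\psi(t)\,v_tv_t^{\top}.
\]

\begin{lemma}\label{lem:estimate}
From one trace of $x$ one can compute a random matrix whose entries are at most $N/p$ in magnitude, and whose expectation is entrywise within $\exp(-K^6)$ of $G_\psi$.
\end{lemma}
\begin{proof}
Let $U$ be the trace. For each index $i$ of $U$, split $U_{<i}$ into two strings as in Lemma~\ref{lem:split}. Let $Y_i(a)$ be the product of the $\pm1$ symbols of the first string at the offsets $eB$ from its end selected by $a$. Set $Y_i(a)=0$ if that string is too short. Define $Y'_i$ from the second string in the same way, and output
\[
\frac1p\sum_i\psi(U_{>i})\,Y_iY_i'^{\top}.
\]
Position $t$ of $x$ is retained with probability $p$. Given this, the two strings are independent $p'$-traces of $x_{<t}$, and the remainder of $U$ is an independent $p$-trace of $x_{>t}$. So the expectation of the output is $G_\psi$, except that the indicator in the definition of $v_t$ is omitted. The omission changes each entry by at most $2Nj\exp(-K^7)$.
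\end{proof}

\subsection{Anticoncentration}

Put $A=K^{-8j}$, so that $A=n^{-O(1)}$.

\begin{lemma}\label{lem:anticoncentration}
For every fixed unit vector $\phi$ and every position $t>W$, we have $\Pr_x[\,|\langle\phi,v_t\rangle|\ge A\,]\ge\frac12$.
\end{lemma}
\begin{proof}
Let $X^{(l)}$ be the vector of symbols in the cells of group $l$. Then $\langle\phi,v_t\rangle=T(X^{(1)},\ldots,X^{(j)})$ for a $j$-linear form $T$. A tuple of positions, one from each group, determines an index $a$ through its cells. The coefficient of $T$ at that tuple is $\phi(a)$ times the probability that the probes selected by $a$ fall exactly there.

Fix $a$ with $|\phi(a)|\ge K^{-j/2}$, and let $e_1<\cdots<e_j$ be its probes. Let $Q=K^5=\sqrt B$. Call a position of group $l$ \emph{central} if its distance from $t$ is one of the $Q$ consecutive integers starting at $\lceil e_lB/p'\rceil$. These positions lie in the cell of $e_l$.

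Consider a tuple of central positions. The probability that the probes fall there is a product of $j$ factors of the form
\[
p'\cdot\Pr[\Bin{\Delta-1}{p'}=b-1],\qquad B\le b\le2KB,\quad|\Delta-b/p'|\le Q+1.
\]
Here $b$ and $\Delta$ are the increments in offset and in distance from one probe to the next, beginning at $t$. As $p'\le\frac12$, the binomial has variance $\Theta(b)$, and $b-1$ is within $O(\sqrt b)$ of its mean. By Stirling's formula each factor is $\Omega(p'/\sqrt b)\ge K^{-7}$. Hence every coefficient of $T$ at a central tuple has magnitude at least $A$.

Now substitute $X^{(1)},X^{(2)},\ldots$ into $T$ one at a time. After $l$ substitutions we have a form in the remaining $j-l$ groups. Let $\gamma_l$ be the fraction of its $Q^{j-l}$ central coefficients that are \emph{small}, meaning of magnitude less than $A$. We have $\gamma_0=0$, and $\gamma_j$ is the indicator of $|\langle\phi,v_t\rangle|<A$.

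A central coefficient at stage $l$ is a linear form in $X^{(l)}$. Among the coefficients of this linear form are $Q$ central coefficients of stage $l-1$, and these sets of size $Q$ partition the central coefficients of stage $l-1$. Call the linear form \emph{poor} if more than $(1-1/K)Q$ of these $Q$ are small. The fraction of poor forms is at most $\gamma_{l-1}/(1-1/K)$. Any other form has at least $K^4$ coefficients of magnitude at least $A$. By Fact~\ref{fact:rogozin}, it takes a small value with probability $O((\sigma K^4)^{-1/2})=O(K^{-3/2})$. Therefore
\[
\E[\gamma_l]\le\frac{\E[\gamma_{l-1}]}{1-1/K}+O(K^{-3/2}).
\]
Since $j\le K$, we get $\E[\gamma_j]=O(K^{-1/2})\le\frac12$.
\end{proof}

For an interval $J$ of positions, write
\[
\near_J(\phi)=\sum_{t\in J}\langle\phi,v_t\rangle^2,\qquad \far_J(\phi)=\sum_{t\notin J}\langle\phi,v_t\rangle^2 .
\]
Say that $x$ is \emph{anchored} if, for every interval $J\subseteq\{1,\ldots,N\}$ of $m$ positions, some unit vector $\phi$ has $\far_J(\phi)=0$ and $\near_J(\phi)\ge A^2$.

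\begin{lemma}\label{lem:anchored}
The string $x$ is anchored with probability at least $1-1/n$.
\end{lemma}
\begin{proof}
Let $J=(b,b+m]$ and $t_i=b+1+iW$ for $1\le i\le K^2$. The windows $[t_i-W,t_i)$ are disjoint. Since $m\ge(K^2+1)W$, they are also disjoint from $[t-W,t)$ for every $t\notin J$. Condition on all bits outside these $K^2$ windows. This fixes the vectors $v_t$ with $t\notin J$. There are fewer than $K^j$ of them, so we can fix a unit vector $\phi$ orthogonal to them all.

The events $|\langle\phi,v_{t_i}\rangle|\ge A$ are now independent. By Lemma~\ref{lem:anticoncentration}, they all fail with probability at most $2^{-K^2}$. A union bound over $J$ finishes the proof, because $K\ge\log n$ and $N=n^{O(1)}$.
\end{proof}

\subsection{Main Lemma}

\begin{proposition}\label{prop:anchor}
Suppose that $x$ is anchored and $x_{\le d}$ is known. Let $J\subseteq\{1,\ldots,d\}$ be an interval of $m$ positions, let $\exp(-K^4)\le\eps\le1$, and let $\psi_1,\ldots,\psi_L$ be functions from strings to $[-1,1]$. From $n^{O(1)}\eps^{-2}\log(2L)$ traces one can compute a probability distribution $\pi$ on $J$ and numbers $\mu_1,\ldots,\mu_L$ such that, with probability at least $1-N^{-3}$,
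\[
\Big|\mu_i-\sum_{t\in J}\pi(t)\bar\psi_i(t)\Big|\le\eps\qquad\text{for all }i.
\]
The running time is polynomial in $n$, $L$, $1/\eps$ and the time needed to evaluate the $\psi_i$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:estimate} and Hoeffding's inequality, we can estimate $G_1$ (the case $\psi\equiv1$) and every $G_{\psi_i}$ to within $A^2\eps/8$ in operator norm. Denote the symmetrized estimates by $\widehat G_1$ and $\widehat G_{\psi_i}$.

The quadratic form $\near_J$ is known exactly, since it depends only on $x_{\le d}$. Also $\far_J(\phi)=\phi^\top G_1\phi-\near_J(\phi)$. By an eigenvector computation, choose a unit vector $\phi$ that maximizes
\[
\near_J(\phi)-\frac2\eps\big(\phi^\top\widehat G_1\phi-\near_J(\phi)\big).
\]
This objective is within $A^2/4$ of $\near_J-\frac2\eps\far_J$. As $x$ is anchored, the maximizer satisfies $\near_J(\phi)-\frac2\eps\far_J(\phi)\ge A^2/2$. In particular,
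\[
\near_J(\phi)\ge A^2/2\qquad\text{and}\qquad\far_J(\phi)\le\tfrac\eps2\near_J(\phi).
\]
Set $\pi(t)=\langle\phi,v_t\rangle^2/\near_J(\phi)$ for $t\in J$, and $\mu_i=\phi^\top\widehat G_{\psi_i}\phi/\near_J(\phi)$. The positions outside $J$ contribute at most $\eps/2$ to the error in $\mu_i$. The estimation of $G_{\psi_i}$ contributes at most $\eps/4$.
\end{proof}

\section{Isolating a Prefix by Subsequence Counts}\label{sec:isolate}

This section does not involve the deletion channel. Put
\[
H=m^2,\qquad h=\lceil20\sigma^{-1}\log m\rceil,\qquad\nu=\lceil\log n/\log m\rceil,\qquad r=2(\nu+1)h .
\]
Since $\log m=O(\log n)$, we have $r=O(\sigma^{-1}\log n)=O(K)$.

Let $\mathcal V$ be the space of homogeneous polynomials of degree $h$ in $Z_0,Z_1$, with the monomials as an orthonormal basis. For a power series $F$, let $[F]_h\in\mathcal V$ be its part of degree $h$.

\begin{lemma}\label{lem:leaves}
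Let $\mathcal U\subseteq\mathcal V$ be a fixed subspace of dimension at most $H$, and let $w$ be a $\sigma$-smoothed string of length $h$. With probability at least $1-m^{-16}$, there is a linear functional on $\mathcal V$ of norm at most $\sqrt2$ that vanishes on $\mathcal U$ and takes the value $1$ at $Z_w$.
\end{lemma}
\begin{proof}
The squared lengths of the projections of the monomials onto $\mathcal U$ sum to $\dim\mathcal U$. So at most $2H$ monomials are at distance less than $1/\sqrt2$ from $\mathcal U$. Every other monomial has a functional as described. The failure probability is therefore at most $2H(1-\sigma)^h\le2m^{-18}$.
\end{proof}

\begin{lemma}\label{lem:isolate}
Let $y$ be a $\sigma$-smoothed string of length greater than $H$. With probability at least $1-2n^{-7}$, there are an integer $1\le s\le r/2$ and a feature $\delta$ of degree at most $2h$ such that
\[
\delta(y_{\le t})=\mathbf 1[t=s]\ \text{ for }0\le t\le H,\qquad|\delta(g)|\le2(|g|+r)^{2h}\ \text{ for all strings }g.
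\]
\end{lemma}
\begin{proof}
We try each $s\in\{h,2h,\ldots,\nu h\}$, and treat the shorter and the longer prefixes separately.

\emph{Shorter prefixes.} Let $\Lambda_-(g)=[S(y_{\le s-h})^{-1}S(g)]_h$. The vectors $\Lambda_-(y_{\le t})$ with $t<s-h$ are determined by $y_{\le s-h}$. For $s-h\le t\le s$ we have $\Lambda_-(y_{\le t})=[S(y_{(s-h,t]})]_h$. This is zero for $t<s$, and it is the monomial of $y_{(s-h,s]}$ for $t=s$. Condition on $y_{\le s-h}$ and apply Lemma~\ref{lem:leaves}. Except with probability $m^{-16}$, composing $\Lambda_-$ with the resulting functional gives a function $\delta_-$ that is $1$ at $y_{\le s}$ and $0$ at every shorter prefix.

\emph{Longer prefixes.} Let $\Lambda_+(g)=[S(g)^{-1}S(y_{\le s+h})]_h$. For $s+h<t\le H$ we have $\Lambda_+(y_{\le t})=[S(y_{(s+h,t]})^{-1}]_h$, which is determined by $y_{>s+h}$. For $s\le t\le s+h$ we have $\Lambda_+(y_{\le t})=[S(y_{(t,s+h]})]_h$. This is zero for $t>s$, and it is the monomial of $y_{(s,s+h]}$ for $t=s$. Condition on $y_{>s+h}$ and apply Lemma~\ref{lem:leaves}. Except with probability $m^{-16}$, we obtain a function $\delta_+$ that is $1$ at $y_{\le s}$ and $0$ at $y_{\le t}$ for $s<t\le H$.

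\emph{Choosing $s$.} Reveal $y$ from left to right. Any $i$ given trials of the first kind all fail with probability at most $m^{-16i}$. So at least half of the $\nu$ trials of this kind fail with probability at most $2^\nu m^{-8\nu}\le n^{-7}$. Revealing $y$ from right to left gives the same bound for the second kind. Outside these two events, both constructions succeed for some $s$. Take $\delta=\delta_-\delta_+$ for that $s$. The bounds on its degree and size follow from Lemma~\ref{lem:features}(i) and (iii).
\end{proof}

\section{Reading One Bit at Small Retention}\label{sec:smallp}

Fix a step $d$ and write $y=x_{>d}$. Put
\[
z=1-1/m,\qquad k=5h+2\lceil3\sqrt r+5\rceil+1,
\]
so that $k=O(K\log K)$. For a string $u$ and a feature $f$, define
\[
\Psi(u)=\sum_{0\le t<|u|}z^tS(u_{\le t}),\qquad \mathcal M(f)=\sum_{0\le t<|y|}z^tf(y_{\le t}).
\]
Thus $\mathcal M(f)$ is a linear combination of coefficients of $\Psi(y)$. Let $M$ be the matrix of the quadratic form $f\mapsto\mathcal M(f^2)$ on features of degree at most $k$. We first estimate $M$, and then show that it determines $y_1$.

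\begin{lemma}\label{lem:moments}
Let $\eta=m^{-Ck}$ for a constant $C$. If $x$ is anchored and $x_{\le d}$ is known, then $n^{O(1)}m^{O(k)}$ traces and time suffice to compute a symmetric matrix $\widehat M$ such that $\|\widehat M-M\|_{\mathrm{op}}\le\eta$ with probability at least $1-N^{-3}$.
\end{lemma}
\begin{proof}
Let $\zeta=1-1/(pm)$, so that $1-p+p\zeta=z$. For $|w|\le2k$ define
\[
\psi_w(V)=\frac1p\Big(\frac z{p\zeta}\Big)^{|w|}\sum_{i=1}^{|V|}\zeta^{i-1}\binom{V_{<i}}w .
\]
If $V'\sim\Del{p}{g}$, then summing over the occurrences of $w$ in $g$ gives
\[
\E\Big[\zeta^{|V'|}\binom{V'}w\Big]=\binom gw(p\zeta)^{|w|}z^{|g|-|w|}.
\]
Now let $V\sim\Del{p}{u}$, and sum over the position of $u$ from which $V_i$ comes. We find that $\E[\psi_w(V)]$ is the coefficient of $Z_w$ in $\Psi(u)$. The identity $\sum_{i\ge0}\zeta^i\binom i{|w|}=\zeta^{|w|}(1-\zeta)^{-|w|-1}$ shows that $0\le\psi_w\le m^{|w|+1}$.

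Apply Proposition~\ref{prop:anchor} to $J=(d-m,d]$ and the functions $m^{-2k-1}\psi_w$. Since $\Psi(uy)=\Psi(u)+z^{|u|}S(u)\Psi(y)$, it gives estimates, with error at most $m^{2k+1}\eps$, of the coefficients of degree at most $2k$ in
\[
\sum_{t\in J}\pi(t)\Psi(x_{>t})=\alpha+\beta\,\Psi(y),
\]
where
\[
\alpha=\sum_{t\in J}\pi(t)\Psi(x_{(t,d]}),\qquad\beta=\sum_{t\in J}\pi(t)z^{d-t}S(x_{(t,d]}).
\]
Both $\alpha$ and $\beta$ are known.

To invert $\beta$, use the submultiplicative norm $\|\sum c_wZ_w\|_*=\sum|c_w|(100m)^{-|w|}$. For $|u|\le m$ we have $\|S(u)-1\|_*\le e^{0.01}-1<\frac12$. The constant term $\beta_0$ of $\beta$ is at least $z^m\ge\frac14$, and $\beta/\beta_0$ is a convex combination of such series $S(u)$. Hence $\|\beta^{-1}\|_*\le8$. Subtracting $\alpha$ and multiplying by $\beta^{-1}$ gives the coefficients of $\Psi(y)$ up to degree $2k$, with error $m^{O(k)}\eps$.

By Lemma~\ref{lem:features}(i) and (iv), each entry of $M$ is a combination of these coefficients with total weight $2^{O(k)}$. So it suffices to take $\eps=m^{-O(k)}$, which is larger than $\exp(-K^4)$.
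\end{proof}

Say that a string $u\in\{0,1\}^r$ \emph{passes} if
\begin{equation}\label{eq:test}
f(u)^2\le2\,f^\top(\widehat M+2\eta I)f\qquad\text{for every feature $f$ of degree at most $k$.}
\end{equation}
Equivalently, $\xi^\top(\widehat M+2\eta I)^{-1}\xi\le2$ for the vector $\xi=(\binom uw)_{|w|\le k}$. This can be checked in time $2^{O(k)}\mathrm{poly}(r)$.

\begin{lemma}\label{lem:test}
Let the constant $C$ in Lemma~\ref{lem:moments} be large enough. Suppose that $\|\widehat M-M\|_{\mathrm{op}}\le\eta$ and that $y$ satisfies the conclusion of Lemma~\ref{lem:isolate}. Then $y_{\le r}$ passes, and every string that passes begins with $y_1$.
\end{lemma}
\begin{proof}
The right side of~\eqref{eq:test} lies between $2\mathcal M(f^2)$ and $2\mathcal M(f^2)+6\eta\|f\|^2$. Since $\mathcal M(f^2)\ge z^rf(y_{\le r})^2$ and $z^r\ge\frac12$, the string $y_{\le r}$ passes.

Now suppose that $u_1\ne y_1$. Take $s$ and $\delta$ from Lemma~\ref{lem:isolate}. No prefix of $u$ equals $y_{\le s}$. The feature
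\[
F(g)=\sum_{0\le t<|g|}\delta(g_{\le t})^2
\]
satisfies $F(y_{\le t})=\mathbf 1[t>s]$ for $t\le H$. We choose a feature $f$ according to the value of $F(u)$.

\emph{Case 1: $F(u)\le\frac12$.} Take $f(g)=(1-F(g))(|g|/s)^h$. As $|u|=r\ge2s$, we have $f(u)\ge2^{h-1}$. On the other hand, $\sum_{t\le H}f(y_{\le t})^2\le s+1$.

\emph{Case 2: $F(u)>\frac12$.} Some proper prefix $u'$ of $u$ has $\delta(u')^2\ge1/(2r)$. By Fact~\ref{fact:deck} there is a string $w$ with $|w|\le3\sqrt r+5$ and $\binom{u'}w\ne\binom{y_{\le s}}w$. Take
\[
f(g)=\sum_{0\le t<|g|}\delta(g_{\le t})^2\left(\binom{g_{\le t}}w-\binom{y_{\le s}}w\right)^2 .
\]
The counts are integers, so $f(u)\ge1/(2r)$. On the other hand, $f(y_{\le t})=0$ for every $t\le H$.

In both cases Lemma~\ref{lem:features}(i) and (ii) show that $f$ has degree at most $k$. The bound on $\delta$ gives $|f(g)|\le(|g|+r)^{O(k)}$ for all $g$. This has two consequences. First, since $m=K^{17}$ is much larger than $k\log m$,
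\[
\sum_{t>H}z^tf(y_{\le t})^2\le\sum_{t>m^2}e^{-t/m}(2t)^{O(k)}\le\frac1m .
\]
Second, $\|f\|\le m^{O(k)}$ by Lemma~\ref{lem:features}(iv), so $6\eta\|f\|^2\le1/m$ when $C$ is large.

The right side of~\eqref{eq:test} is therefore at most $2(s+1)+3/m$ in Case 1, and at most $3/m$ in Case 2. The left side is at least $4^{h-1}$ and $1/(4r^2)$ respectively. Since $2^h\ge m$ and $s\le r=O(K)$, the string $u$ fails in both cases.
\end{proof}

\section{Reading One Bit at Small Perturbation}\label{sec:smallsigma}

We use the result of Burudgunte, Valiant and Wang in a local form. It is obtained from their base case~\cite[Lemma 42]{BVW} and induction step~\cite[Proposition 36]{BVW}, iterated as in their proof of Theorem 43 but stopped once the window length $D=2R$ reaches $D_0$. The parameters in those two statements do not depend on the lengths of the strings. The bound on the span below follows from their invariants $\mathrm{span}\le\sqrt{RP\log(1/\tau)}$ and $\log(1/\tau)\le R^{0.8}P^2$.

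\begin{theorem}[From~\cite{BVW}]\label{thm:BVW}
There is an absolute constant $c_1$ such that the following holds for all large $D_0$. Let two strings of equal length agree in their first $d\ge(D_0/p)^{c_1}$ bits and differ in bit $d+1$. Then there are an integer $D\in[D_0,(D_0/p)^{c_1}]$, a probability $P\in[p(\log D_0)^{-c_1},p]$, a set $\mathcal S$ of positive integers with minimum $1$ and maximum at most $D^{0.9}P$, and a shift $\ell\ge0$ with this property. If the first $d-D$ bits of each string are removed and $V$ is a $P$-trace of what remains, then the two values of $\E[\prod_{i\in\mathcal S}V_{i+\ell}]$ differ by at least $\exp(-p^{-7/3}(\log D_0)^{c_1})$. Bits beyond the end of $V$ are read as $0$.
\end{theorem}

Take $D_0=m^4$ and $\tau=\exp(-p^{-7/3}(\log D_0)^{c_1})$, so that $\tau\ge\exp(-K^3)$. Fix the padding exponent $C_0\ge3$ so that $m^{C_0}\ge(D_0/p)^{c_1}+m$. An anchor gives a random starting point rather than the exact point $d-D$. The next lemma shows that this costs only a polynomial factor.

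\begin{lemma}\label{lem:shift}
In the setting of Theorem~\ref{thm:BVW}, let the strings have length $N$, and let $\pi$ be any distribution on $(d-D-m,d-D]$. Remove the first $t\sim\pi$ bits instead of the first $d-D$. Then for some shift $0\le\ell\le N$ the two expectations differ by at least $\tau/(12N)$.
\end{lemma}
\begin{proof}
Let $\Delta(\ell)$, $\Delta_0(\ell)$ and $\Delta_\pi(\ell)$ be the differences of the expectations when we remove $d-D$ bits, $d-\lceil D/2\rceil$ bits and $t\sim\pi$ bits respectively. Set all three to zero for $\ell<0$. They are bounded by $1$ and supported in $[0,N]$.

Let $Y_0\sim\Bin{\lfloor D/2\rfloor}{P}$, and let $Y\in[0,m]$ be the number of bits retained from $(t,d-D]$. We claim that
\begin{equation}\label{eq:convolutions}
\Delta(\ell)=\E[\Delta_0(\ell-Y_0)]+O(e^{-m}),\qquad\Delta_\pi(\ell)=\E[\Delta(\ell-Y)]+O(e^{-m}).
\end{equation}
In each identity, condition on the number of bits retained from the extra initial segment. If this number is at most $\ell$, it just shifts the statistic. If it exceeds $\ell$, use the same deletions in both strings. The two products then agree unless fewer than $\max\mathcal S\le DP/4$ of the last $\lceil D/2\rceil$ common bits are retained. That has probability $\exp(-\Omega(DP))$, and $DP\ge m^3$. This proves~\eqref{eq:convolutions}.

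Write $\widehat\Delta(\theta)=\sum_\ell\Delta(\ell)e^{i\ell\theta}$, with $\theta$ taken modulo $2\pi$ and of least magnitude. Since $P\le\frac12$, the first identity gives
\[
|\widehat\Delta(\theta)|\le O(N)\big(\exp(-\Omega(DP\theta^2))+e^{-m}\big),
\]
which is less than $\tau$ whenever $|\theta|>1/m$. But $\max_\theta|\widehat\Delta(\theta)|\ge\max_\ell|\Delta(\ell)|\ge\tau$. So $|\widehat\Delta(\theta)|\ge\tau$ for some $|\theta|\le1/m$. At this frequency $|\E[e^{i\theta Y}]|\ge\cos1>\frac12$. The second identity now gives $|\widehat\Delta_\pi(\theta)|\ge\tau/4$, and this is a sum of at most $N+1$ terms.
\end{proof}

\begin{proposition}\label{prop:smallsigma}
If $x$ is anchored, then step $d$ can be carried out from $n^{O(1)}\tau^{-2}$ traces with failure probability at most $N^{-2}$.
\end{proposition}
\begin{proof}
Call a string of length $N$ a \emph{candidate} if it begins with $x_{\le d}$. For each pair of candidates that differ in bit $d+1$, fix $(D,P,\mathcal S)$ as in Theorem~\ref{thm:BVW}. For each $0\le\ell\le N$, let $\psi(V)$ be the expected product of the bits at positions $\mathcal S+\ell$ after each bit of $V$ is kept with probability $P/p$. This defines at most $4^N(N+1)$ functions in all.

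For each of the at most $N$ values of $D$, apply Proposition~\ref{prop:anchor} to the corresponding functions, with $J=(d-D-m,d-D]$ and $\eps=\tau/(30N)$. Given the resulting distributions $\pi$, every candidate predicts a value for every estimate. Output bit $d+1$ of any candidate whose predictions are all within $\eps$ of the estimates.

When the estimates are accurate, $x$ is such a candidate. By Lemma~\ref{lem:shift}, a candidate with the wrong bit differs from $x$ by more than $2\eps$ in some prediction, so it is not chosen.
\end{proof}

\section{Main Result}\label{sec:main}

In this section $x$ is again the original string of length $n$. We prove the lower bound and then assemble the theorem.

\subsection{Lower Bound}

\begin{lemma}\label{lem:lower}
There is an absolute constant $p_0>0$ such that the following holds. If $1/n\le p\le p_0$ and $\sigma\ge p^{1/5}$, then for every $\sigma$-smoothed distribution, reconstruction with probability $\frac23$ requires $\exp(\Omega(\log^2(1/p)))$ traces.
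\end{lemma}
\begin{proof}
Let $\ell=\lfloor p^{-1/2}\rfloor$, $b=\lfloor\frac12\log_2\ell\rfloor$ and $u=x_{\le\ell}$. Give the algorithm $x_{>\ell}$, which is independent of $u$, together with $T$ traces of $u$. From these it can simulate $T$ traces of $x$.

Replace each trace of $u$ that has more than $b$ bits by a blank. The probability that any trace is replaced is at most $T(\ell p)^{b+1}\le Tp^{(b+1)/2}$. A trace of $u$ equals $w$ with probability $\binom uwp^{|w|}(1-p)^{\ell-|w|}$. So the law of the modified observations depends on $u$ only through the vector $(\binom uw)_{|w|\le b}$.

This vector has at most $2\sqrt\ell$ entries, each an integer between $0$ and $\ell^b$. It therefore takes at most $\exp(O(\sqrt\ell\log^2\ell))$ values. Each value of $u$ has probability at most $e^{-\sigma\ell}$. Hence the algorithm recovers $u$ with probability at most
\[
\exp\big(O(\sqrt\ell\log^2\ell)-\sigma\ell\big)+Tp^{(b+1)/2}.
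\]
We have $\sigma\ell\ge\frac12p^{-3/10}$ and $\sqrt\ell\le p^{-1/4}$, so the first term is below $\frac16$ when $p_0$ is small. Thus $T\ge\frac12p^{-(b+1)/2}$.
\end{proof}

For fixed $p<1$, the dependence on $1/\sigma$ cannot be made polynomial either. Let $u$ be any string of length $\lfloor1/(10\sigma)\rfloor$. Flip each of its bits with probability $\sigma$, and append fair bits. With probability at least $0.9$ nothing is flipped, so a smoothed algorithm yields one that recovers every such $u$ with probability at least $\frac12$. By~\cite{OAIlower}, this takes $(1/\sigma)^{\Omega(\log\log(1/\sigma))}$ traces as $\sigma\to0$.

\subsection{Proof of Main Theorem}

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that the following holds for all large $n$. Let $1/n\le p\le1$, $1/n\le\sigma\le\frac12$ and $\lambda=\frac{\log n}{\sigma p}$.
\begin{itemize}
\item[\textup{(a)}] A $\sigma$-smoothed string of length $n$ can be reconstructed with probability $1-O(1/n)$ from $n^c\exp(c\sigma^{-1}\log^2\lambda)$ traces, in time $n^{c/\sigma}\exp(c\sigma^{-1}\log^2\lambda)$.
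\item[\textup{(b)}] It can also be reconstructed with probability $1-O(1/n)$ from $n^c\exp(p^{-7/3}\log^c\lambda)$ traces.
\item[\textup{(c)}] Let $\sigma$ be constant. For $1/n\le p\le\exp(-\sqrt{\log n})$, the optimal number of traces is $\exp(\Theta(\log^2(1/p)))$. Polynomially many traces suffice if and only if $\log(1/p)=O(\sqrt{\log n})$, and then polynomial time suffices too. The constants in this part may depend on $\sigma$.
\end{itemize}
\end{theorem}
\begin{proof}
Pad the string and perform the $n$ steps in order, with fresh traces for each. By Lemmas~\ref{lem:anchored} and~\ref{lem:isolate}, with probability $1-O(1/n)$ the padded string is anchored and the suffix at every step satisfies the conclusion of Lemma~\ref{lem:isolate}. Fix such a string. It is enough to bound the probability that a step fails when it is given the correct prefix.

For (a), compute $\widehat M$ by Lemma~\ref{lem:moments}, search $\{0,1\}^r$ for a string that passes, and output its first bit. By Lemma~\ref{lem:test} the step fails with probability at most $N^{-3}$. It uses $n^{O(1)}m^{O(k)}$ traces. By the inequality of arithmetic and geometric means,
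\[
k\log m=O\Big(\sigma^{-1}\log^2m+\sqrt{\log n\cdot\sigma^{-1}\log^2m}\Big)=O\big(\sigma^{-1}\log^2\lambda+\log n\big).
\]
This gives the bound on the number of traces. The search multiplies the running time by at most $2^r=n^{O(1/\sigma)}$.

For (b), use Proposition~\ref{prop:smallsigma} at every step. Since $\log D_0=O(\log\lambda)$ and $\lambda\ge\log n$ is large, we have $\tau^{-2}\le\exp(p^{-7/3}\log^c\lambda)$ for any $c\ge c_1+1$.

For (c), note that $\log^2\lambda\le2\log^2(1/p)+O((\log\log n)^2)$ when $\sigma$ is constant. So (a) bounds both the number of traces and the time by $\exp(O(\log n+\log^2(1/p)))$. Lemma~\ref{lem:lower} gives the lower bound $\exp(\Omega(\log^2(1/p)))$ once $p$ is below a constant. Both assertions follow.
\end{proof}

\section{Technical Ingredients}\label{sec:tools}

We used two published results besides those of~\cite{BVW,OAIlower}. The first is a special case of the Kolmogorov--Rogozin inequality.

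\begin{fact}[From~\cite{Rogozin}]\label{fact:rogozin}
Let $X_i$ be independent $\pm1$ variables, each taking either value with probability at least $\sigma$. If at least $L$ of the real numbers $c_i$ have magnitude at least $A>0$, then $\Pr[\,|\sum_ic_iX_i|<A\,]=O(1/\sqrt{\sigma L})$.
\end{fact}

\begin{fact}[From~\cite{KR}]\label{fact:deck}
If $u\ne u'$ are binary strings of length at most $r$, then $\binom uw\ne\binom{u'}w$ for some $w$ with $|w|\le\frac{16}7\sqrt r+5$.
\end{fact}

The result of~\cite{KR} is stated for strings of equal length. Strings of different lengths already differ in the count of a single letter.

The last lemma is classical apart from its crude size bounds; see~\cite{CFL}.

\begin{lemma}\label{lem:features}
\mbox{}
\begin{itemize}
\item[\textup{(i)}] The product of features of degrees at most $k$ and $k'$ is a feature of degree at most $k+k'$.
\item[\textup{(ii)}] If $f$ is a feature of degree at most $k$, then $g\mapsto\sum_{0\le t<|g|}f(g_{\le t})$ is a feature of degree at most $k+1$. In particular, $|g|$ is a feature of degree $1$.
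\item[\textup{(iii)}] For a fixed string $u$, each coefficient of degree $h$ in $S(u)^{-1}S(g)$ or in $S(g)^{-1}S(u)$ is a feature of $g$ of degree at most $h$. In either series, the magnitudes of these coefficients sum to at most $(|u|+|g|)^h$.
\item[\textup{(iv)}] The coefficients of a feature $f$ of degree at most $k$ satisfy $|c_w|\le2^k\max_{|g|\le k}|f(g)|$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), the product $\binom gw\binom g{w'}$ counts pairs of occurrences. The union of such a pair is an occurrence of a string $w''$ of length at most $|w|+|w'|$. The number of pairs with a given union depends only on $w$, $w'$ and $w''$.

Part (ii) follows from $\sum_{0\le t<|g|}\binom{g_{\le t}}w=\binom g{w0}+\binom g{w1}$.

For (iii), let $Z'_a=(1+Z_a)^{-1}-1$, which has no constant term. Then
\[
S(g)^{-1}=\sum_w\binom gwZ'_{w_{|w|}}\cdots Z'_{w_1}.
\]
So in both $S(g)$ and $S(g)^{-1}$, the terms of degree at most $h$ involve only counts $\binom gw$ with $|w|\le h$, and they are linear in these counts. Multiplying by a fixed series preserves this. Each series in the statement is a product of $L=|u|+|g|$ factors $(1+Z_a)^{\pm1}$. The sum of magnitudes in degree $h$ is therefore at most the coefficient of $Z^h$ in $(1-Z)^{-L}$, which is at most $L^h$.

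For (iv), write $g_I$ for the subsequence of $g$ on a set $I$ of positions. Then $f(g)=\sum_Ic_{g_I}$. M\"obius inversion gives $c_w=\sum_{I\subseteq\{1,\ldots,|w|\}}(-1)^{|w|-|I|}f(w_I)$.
\end{proof}

\end{document}
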